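\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\epsilon}

\title{Finite subdivision rules without iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every postcritically finite rational map is itself the
subdivision map of a finite subdivision rule. Neither an iterate nor an
isotopy is needed. The same holds for all B\"ottcher expanding Thurston
maps and all expanding Thurston maps, and the latter have cellular Markov
partitions. It follows that the virtual endomorphism of an arbitrary
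Thurston map is contracting if and only if the map is equivalent to the
subdivision map of a contracting finite subdivision rule.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An expanding dynamical system has a Markov partition, and so it can be
coded with finitely many symbols. On a surface one would like the pieces
of the partition to be the cells of a tiling. For a Thurston map
$f\colon S^2\to S^2$ this amounts to finding a finite connected graph
which contains the postcritical set and which $f$ maps into itself. The
map is then the subdivision map of a finite subdivision rule (fsr).

Floyd, Parry and Pilgrim \cite{FPP1} related such a rule $\cR$ to the
virtual endomorphism $\phi_f$ of the orbifold fundamental group. They
proved a linear bound for the iterates of $\phi_f$
\cite[Theorem 6.2]{FPP1}, and they proved that $\phi_f$ is contracting if
and only if $\cR$ is contracting \cite[Theorem 6.5]{FPP1}. Both theorems
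assume that the rule is given. In this paper we construct it.

The general constructions known so far pass to a high iterate of $f$. This
begins with Farrell and Jones \cite{FJ}, who treated expanding covering maps
of surfaces. Invariant Jordan curves for iterates were found by Bonk and
Meyer \cite{BM} for expanding Thurston maps, by Cannon, Floyd and Parry
\cite{CFP1} for rational maps without periodic critical points, and by Gao,
Ha\"issinsky, Meyer and Zeng \cite{GHMZ} for carpet Julia sets. Cui, Gao and
Zeng \cite{CGZ1} found invariant graphs for iterates of all postcritically
finite rational maps, and later \cite{CGZ2} found them inside the Julia set.
Floyd, Parry and Pilgrim \cite{FPP2} showed that high iterates of B\"ottcher
expanding maps are isotopic to subdivision maps, and asked whether the
isotopy can be dispensed with.

If a graph $G$ is invariant under $f^n$, then
$K=G\cup f(G)\cup\dots\cup f^{n-1}(G)$ is invariant under $f$. But $K$ need
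not be a finite graph: Rees \cite{R2} has examples in which its arcs plait
and nest about Cantor sets. In \cite{R1} she overcame this difficulty for
rational maps whose critical points lie in the Fatou set and whose Fatou
components have disjoint closures which are disks. Her graph avoids the
postcritical set. Graphs which contain the postcritical set and are invariant
under the map itself are known for special families, such as polynomials and
most Latt\`es maps \cite{CFP2}. Bonk and Meyer ask in the last chapter of
\cite{BM} whether every expanding Thurston map has a cellular Markov
partition. The introduction of \cite{CGZ1} lists the existence of an
$f$-invariant graph containing the postcritical set as open, even for
rational maps whose Julia set is the sphere or a carpet.

We solve these problems. We make no attempt to control how the arcs of $K$
cross. The set where $K$ fails to be an arc is always invariant and totally
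disconnected. We enclose it in an isolated invariant set, and we regard a
small neighborhood of that set as a finite collection of vertices. The
resulting finite graph is a minor of its own preimage, and this suffices to
produce an invariant graph in the limit. Passing to a limit of successive
preimages is the method of \cite{FJ,BM,CFP1,CGZ1}. Enlarging a
zero-dimensional invariant set to an isolated one is a standard device of
hyperbolic dynamics \cite{A}.

The paper is organized as follows.

\S\ref{sec:defs} fixes terminology and records the shrinking properties
that we use.

\S\ref{sec:net} gives a criterion for a replacement process to converge to
an invariant graph.

\S\ref{sec:iter} applies the criterion to a high iterate of $f$, and
\S\ref{sec:root} applies it again to descend to $f$.

\S\ref{sec:real} contains the main results.
\begin{itemize}
\item {\bf Theorem \ref{thm:main}:} {\em Let $f$ be a postcritically finite
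rational map or, more generally, a B\"ottcher expanding or expanding Thurston
map. Then every finite forward invariant set lies in a finite connected graph
$H$ with $f(H)\subseteq H$, and $f$ is the subdivision map of an fsr.}
\item {\bf Theorem \ref{thm:markov}:} {\em Every expanding Thurston map has
a cellular Markov partition.}
\end{itemize}
In general the graph cannot be taken to be a tree or a Jordan curve, by an
example in \cite{CFP2}.

\S\ref{sec:contr} returns to the theorems of \cite{FPP1}. We remove the
hypothesis from the second, and we prove the converse of the first for maps
without Levy cycles.
\begin{itemize}
\item {\bf Theorem \ref{thm:contr}:} {\em For every Thurston map $f$, the
virtual endomorphism $\phi_f$ is contracting if and only if $f$ is Thurston
equivalent to the subdivision map of a contracting fsr.}
\item {\bf Theorem \ref{thm:conv}:} {\em Suppose that $f$ has no Levy cycle
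or that its orbifold is $(2,2,2,2)$. Then $f$ is Thurston equivalent to a
subdivision map if and only if $\phi_f$ satisfies the linear bound.}
\end{itemize}

\S\ref{sec:levy} states what remains open for maps with Levy cycles.

\section{Basic definitions}\label{sec:defs}

Throughout, $f$ is a Thurston map of degree at least 2 with postcritical set
$P_f$. Distances are measured on the unit sphere. A set $X$ is
\emph{invariant} if $f(X)\subseteq X$. A \emph{preimage} of a connected set
under $f^n$ is a component of its inverse image. A preimage of a continuum
maps onto it. Suppose that an open disk, or a closed Jordan disk whose boundary
misses $P_f$, contains at most one point of $P_f$. Then each of its preimages
is a disk of the same kind, mapped like $z\mapsto z^k$ and branched at most
over that point.

A \emph{graph in $S^2$} is finite and connected and has at least one edge. Its
\emph{faces} are its complementary components, and its \emph{leaves} are its
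points of valence 1. We use the Schoenflies theorem without comment when
thickening arcs and graphs. A map is \emph{monotone} if its point inverses are
connected. An \emph{fsr with subdivision map $f$} is a CW structure on $S^2$
whose tiles have at least three sides, together with a subdivision whose open
cells $f$ maps homeomorphically onto open cells of the original structure; see
\cite[\S2]{FPP1}.

\emph{Expanding maps.} The map $f$ is \emph{expanding} \cite{BM} if $S^2$ has
a finite open cover whose preimages under $f^n$ have diameters tending
uniformly to 0. Periodic critical points are allowed. For such a map we put
$J=M=S^2$.

\emph{B\"ottcher expanding maps.} Let $P_f^\infty$ be the union of the cycles
which contain critical points. A smooth Thurston map is \emph{B\"ottcher
expanding} if it expands a complete length metric on
$S^2\setminus P_f^\infty$ and its first return maps at the points of
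$P_f^\infty$ are locally conjugate to power maps \cite{BD}. Every
postcritically finite rational map is B\"ottcher expanding. We use only the
following facts, which are classical for rational maps and are collected in
\cite[\S2]{FPP2}.

The Fatou set is the basin of $P_f^\infty$. Its complement, the Julia set $J$,
is a continuum with $f^{-1}(J)=J$. The Fatou component of each
$p\in P_f^\infty$ has a parametrization $\psi_p$ by the unit disk which extends
continuously to the closed disk, and in these coordinates $f$ is a power map.
For some $r<1$, the complement $M$ of the disks $D_p=\psi_p(\{|z|<r\})$ has a
finite cover by open sets whose preimages under $f^n$ have diameters tending
uniformly to 0. The set $J$ lies in the interior of $M$, and it consists of the
points whose orbits stay in $M$.

By lifting, every Fatou component has such a parametrization. Its only
preperiodic point is its center. The images of closed radii are called
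\emph{rays}.

\emph{Shrinking.} In \S\S\ref{sec:defs}--\ref{sec:real} we assume that $f$
belongs to one of these two classes. A Lebesgue number of the cover provides
$\delta_0>0$ and a decreasing sequence $\mu_n\to0$ such that, for connected
sets $C$,
\begin{equation}\label{eq:shrink}
f^n(C)\cap M\ne\emptyset\ \text{ and }\ \diam f^n(C)\le\delta_0
\quad\Longrightarrow\quad \diam C\le\mu_n .
\end{equation}

\begin{lemma}\label{lem:cells}
Let $\chi$ be a continuous map from a closed interval or closed disk to $M$
which maps the interior into $S^2\setminus P_f$. Then the diameters of the
lifts of $\chi$ by $f^n$ tend uniformly to 0. Moreover, $J$ is locally
connected.
\end{lemma}
\begin{proof}
Cover the domain by $L$ continua whose images have diameter at most
$\delta_0$. Then every lift has diameter at most $L\mu_n$.

A Fatou component which misses $P_f$ is a lift, under some $f^n$, of one of the
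finitely many components which miss $P_f$ but whose images do not. So the
diameters of the Fatou components tend to 0. Their boundaries are locally
connected. By \cite[Chapter VI, \S4]{W}, these two properties imply that $J$ is
locally connected.
\end{proof}

\begin{lemma}\label{lem:chain}
For every $\ep>0$ there exists $\delta=\delta(\ep)\in(0,\ep]$ with the following
property. Let $y_0,\dots,y_{r+1}\in J$. For $0\le i\le r$ let $C_i$ be a
connected set containing $y_i$ and $y_{i+1}$ with $\diam f^i(C_i)<\delta$. Then
$\diam(C_0\cup\dots\cup C_r)<\ep$.
\end{lemma}
\begin{proof}
We may assume that $\ep\le\delta_0$. Choose $n$ with $\mu_n<\ep/2$. Since $f$ is
finite-to-one, there is $\delta$ such that a connected set $C$ with
$\diam f^i(C)<\delta$ for some $i<n$ has diameter less than $\ep/2n$. This
handles $r<n$. If $r\ge n$, then by induction on $r$ the union of
$f^n(C_n),\dots,f^n(C_r)$ has diameter less than $\ep$. So
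$C_n\cup\dots\cup C_r$ has diameter at most $\mu_n$ by \eqref{eq:shrink}, and
the lemma follows.
\end{proof}

Some of the sets $C_i$ may be points. Hence the same $\delta(\ep)$ works for
every iterate of $f$.

\emph{Marked sets.} A \emph{marked set} is a finite invariant set $V$ which
contains $P_f$ and at least two points of $J$. We fix one for
\S\S\ref{sec:net}--\ref{sec:root}.

\section{Networks and replacements}\label{sec:net}

This section describes a process which replaces vertices by trees and edges by
paths, and gives a condition under which its limit is an invariant graph.

\emph{Networks.} A \emph{network} is a continuum $N$ with
$V\cap J\subseteq N\subseteq J$ which is the union of finitely many
\emph{nodes} and \emph{links}. The nodes are pairwise disjoint continua of
diameter at most $\delta_0$. The links are pairwise disjoint arcs which miss
$V$, and each meets the union of the nodes exactly in its two endpoints.

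The nodes and links are the \emph{pieces of level} 0. Their preimages under
$f^j$ are the nodes and links of level $j$. These are the vertices and edges of
an abstract graph $\Gamma_j$, which may have loops. A node is \emph{marked} if
it meets $V$. The diameters of the pieces of level $j$ tend uniformly to 0, by
\eqref{eq:shrink} and Lemma~\ref{lem:cells}.

\emph{Replacements.} A \emph{replacement of size $\delta$} assigns to every piece
$X$ of level 0 a set $X^+$ of pieces of level 1, and an open disk $O_X$ which
contains $X$ and all members of $X^+$. We require the following.
\begin{enumerate}
\item[(R1)] The sets $X^+$ are pairwise disjoint. For a node $v$, the set $v^+$
consists of the vertices and edges of a tree in $\Gamma_1$, possibly a single
vertex. For a link $e$, the set $e^+$ consists of the edges and inner vertices
of a nontrivial edge path in $\Gamma_1$ which is simple except that its ends may
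coincide.
\item[(R2)] For a link $e$, the disk $O_e$ misses $V$. For a node $v$, the disk
$O_v$ contains at most one point of $V$, and such a point lies both in $v$ and
in a node of $v^+$.
\item[(R3)] The two endpoints $a$ of a link $e$ correspond to the two ends $a^+$
of the path $e^+$. If $a$ lies in the node $v$, then $a^+$ lies in a node of
$v^+$, and a path in $O_e\cap O_v$ joins $a$ to $a^+$.
\item[(R4)] Every point of a member of $X^+$ is joined to $X$ by a continuum in
$O_X$ of diameter less than $\delta$.
\end{enumerate}

\emph{Lifting a replacement.} Let $X$ be a piece of level $j$. Let $O_X$ be the
preimage of $O_{f^j(X)}$ under $f^j$ which contains $X$. By (R2), $X$ is the full
inverse image of $f^j(X)$ in $O_X$. Let $X^+$ be the set of pieces of level
$j+1$ in $O_X$ which $f^j$ maps to members of $f^j(X)^+$. Then
$f(X^+)=f(X)^+$ for $j\ge1$, and (R1)--(R3) hold at level $j$.

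This is immediate from path lifting, except for the claim that $v^+$ is a tree
when $f^j$ is not injective on $O_v$. In that case $f^j|O_v$ is branched over a
point $p\in V$, and the node $u$ of $f^j(v)^+$ containing $p$ has one preimage in
$O_v$. Every other member $Y$ of $f^j(v)^+$ lies in the disk $O_Y$, which misses
$V$, so $Y$ is evenly covered. Hence $v^+$ consists of copies of the branches of
$f^j(v)^+$ at $u$, joined at one vertex. It is a tree.

\emph{The graphs $\Sigma_j$.} Put $\Sigma_0=\Gamma_0$, and suppose that the
connected subgraph $\Sigma_j\subseteq\Gamma_j$ has been defined. For a node $v$
of $\Sigma_j$, let $T_v$ be the smallest subtree of $v^+$ which contains
\begin{itemize}
\item the ends in $v^+$ of the paths $e^+$, where $e$ is a link of $\Sigma_j$, and
\item the marked node of $v^+$, if there is one.
\end{itemize}
Let $\Sigma_{j+1}$ be the union of these trees and paths. Let $N_j$ be the union
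of the pieces of $\Sigma_j$. Then $V\cap J\subseteq N_j\subseteq J$. A
\emph{thread} is a sequence $X_0,X_1,\dots$ such that $X_j$ is a piece of
$\Sigma_j$ and $X_{j+1}\in X_j^+$.

\begin{lemma}\label{lem:track}
Suppose that the replacement has size $\delta(\ep)$, where $\ep\le\delta_0$.
Then every thread $(X_j)$ converges to a point $z$. For every $j$ there is a
continuum $C$ which contains $z$, meets $X_j$ and satisfies
$\diam f^s(C)\le\ep$ for $0\le s\le j$. In particular, $z$ is within $\mu_j$ of
$X_j$.
\end{lemma}
\begin{proof}
Let $i>j$ and $y_i\in X_i$. Given $y_{r+1}\in X_{r+1}$ with $j\le r<i$, apply (R4)
to $f^r(y_{r+1})$ and lift. We obtain a continuum $C_r\subseteq O_{X_r}$ with
$\diam f^r(C_r)<\delta(\ep)$ which joins $y_{r+1}$ to a point $y_r\in X_r$. By
Lemma~\ref{lem:chain}, the union $C'$ of $C_j,\dots,C_{i-1}$ satisfies
$\diam f^s(C')<\ep$ for $s\le j$. So $y_i$ is within $\mu_j$ of $X_j$. Since
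$\diam X_j\to0$, the thread converges. Let $C$ be a subsequential Hausdorff limit
of the continua $C'$ as $i\to\infty$.
\end{proof}

The following condition prevents the limit from touching itself.
\begin{enumerate}
\item[(S)] For every point $z$ there are infinitely many $j$ with this property:
there is a node $v$ of level $j$ such that, for every thread $(X_i)$ converging
to $z$, the piece $X_j$ is $v$ or a link incident to $v$.
\end{enumerate}

\begin{prop}\label{prop:limit}
Suppose that a network $N$ has a replacement of size $\delta(\ep)$, with
$\ep\le\delta_0$, which satisfies {\rm(S)}. Then there is an invariant graph
$G\subseteq J$ which contains $V\cap J$, has all its leaves in $V$, and separates
every two points of $V\setminus J$ that $N$ separates.
\end{prop}
\begin{proof}
Let $\kappa_j\colon\Sigma_{j+1}\to\Sigma_j$ collapse each tree $T_v$ to $v$ and
map each open path $e^+$ homeomorphically to the open edge $e$. This is a
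monotone homotopy equivalence. Let $\Sigma$ be the inverse limit, with
projections $\pi_j\colon\Sigma\to\Sigma_j$. The projections are monotone and
surjective.

We first show that $\Sigma$ is a finite graph. Call a vertex \emph{principal} if
it is marked or has valence other than 2. The first Betti number of $\Sigma_j$
and its number of marked vertices are constant. Its number of unmarked leaves
does not increase, by the minimality of $T_v$. So the number of principal
vertices is bounded. The tree $T_v$ contains a principal vertex exactly when $v$
is principal. Hence for large $j$ it contains exactly one in that case. Then
$\kappa_j$ maps the arcs joining consecutive principal vertices of
$\Sigma_{j+1}$ monotonically onto those of $\Sigma_j$, and it induces a bijection
between these arcs. An inverse limit of arcs under monotone surjections is an arc
\cite{Ca}. So $\Sigma$ is a finite union of arcs joined only at their endpoints.

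For $x\in\Sigma$, the open cells containing the points $\pi_j(x)$ form a thread.
Let $h(x)$ be its limit. If $S$ is the closed star of a vertex of $\Sigma_j$,
then $\diam h(\pi_j^{-1}(S))$ tends uniformly to 0 as $j\to\infty$, by
Lemma~\ref{lem:track}. So $h$ is continuous. By the same lemma, $G=h(\Sigma)$ is
the Hausdorff limit of the sets $N_j$. In particular
$V\cap J\subseteq G\subseteq J$.

Let $z\in G$. By (S), for infinitely many $j$ the fiber $h^{-1}(z)$ lies in
$\pi_j^{-1}(S_j)$ for some closed star $S_j$. These sets are continua, and their
images under $h$ shrink to $z$. So every neighborhood of $h^{-1}(z)$ contains a
continuum which contains $h^{-1}(z)$. Thus $h$ is monotone. Finitely many fibers
of $h$ contain vertices, and every other fiber is a point or an arc inside an
edge. Therefore $G$ is a graph.

To see that $G$ is invariant, we show by induction that $f$ maps $\Sigma_{j+1}$
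into $\Sigma_j$. This is clear for $j=0$. Suppose that $f$ maps $\Sigma_j$ into
$\Sigma_{j-1}$. If $e$ is a link of $\Sigma_j$, then $f(e^+)=f(e)^+$ lies in
$\Sigma_j$. If $v$ is a node of $\Sigma_j$, then $f\colon v^+\to f(v)^+$ is either
an isomorphism or a covering branched over the marked node, which belongs to
$T_{f(v)}$. In both cases the inverse image of $T_{f(v)}$ is a subtree of $v^+$. It
contains the vertices used to define $T_v$, so it contains $T_v$. Hence
$f(N_{j+1})\subseteq N_j$, and $f(G)\subseteq G$.

Next suppose that $N$ separates $p,q\in V\setminus J$. Let
$u\colon S^2\setminus\{p,q\}\to\mathbb C\setminus\{0\}$ be a homeomorphism. By
Eilenberg's criterion, a compact set missing $p$ and $q$ separates them if and
only if $u$ has no continuous logarithm on it. Choose a logarithm of $u$ on each
disk $O_X$. Comparing these at the endpoints of links defines a class
$c_j\in H^1(\Sigma_j;\mathbb Z)$, which vanishes exactly when $u$ has a logarithm
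on $N_j$. By (R3), $c_{j+1}=\kappa_j^*c_j$. Since $c_0\ne0$, every $N_j$ separates
$p$ from $q$. So does the limit $G$.

Finally, repeatedly delete from $G$ any edge which ends at a leaf not in $V$. The
remaining graph $G'$ separates the same points, and it contains every subgraph of
$G$ whose leaves lie in $V$. Since $f$ is locally injective off $f^{-1}(V)$, the
graph $f(G')$ is such a subgraph. So $G'$ is invariant.

This proves Proposition~\ref{prop:limit}.
\end{proof}

\section{Invariant graphs for iterates}\label{sec:iter}

For expanding maps and for rational maps, versions of Proposition~\ref{prop:iter}
below are due to Bonk and Meyer \cite{BM} and to Cui, Gao and Zeng \cite{CGZ2},
respectively. We give a proof which covers all B\"ottcher expanding maps as well.

\begin{lemma}\label{lem:initial}
There is a graph $G_0\subseteq J$ which contains $V\cap J$ and has at most one
point of $V$ in each face.
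\end{lemma}
\begin{proof}
Since $J$ is arcwise connected, it contains a tree which contains $V\cap J$.
Suppose that a face $t$ of the graph built so far contains two points $p,q\in V$.
They lie in different Fatou components. So the locally connected continuum $J$
contains a Jordan curve $C$ which separates them \cite[Chapter VI, \S2]{W}. Since
$t$ is an open disk, some component of $C\cap t$ separates $p$ from $q$ in $t$.
Add this component to the graph. If it is all of $C$, also add an arc of $J$
joining it to the graph. Repeat.
\end{proof}

We give $G_0$ a vertex set containing $V\cap J$, and we give $f^{-n}(G_0)$ the
inverse image of this vertex set.

\begin{lemma}\label{lem:approx}
Let $G_0$ be as in Lemma~\ref{lem:initial}, and let $\eta>0$. For all large $n$,
one can assign to every continuum $X\subseteq J$ a connected subgraph $Y(X)$ of
$f^{-n}(G_0)$ which contains $X\cap f^{-n}(G_0)$ and lies in the
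$\eta$-neighborhood of $X$. If $X$ meets $X'$, then $Y(X)$ meets $Y(X')$.
\end{lemma}
\begin{proof}
For each $p\in V\setminus J$ remove a Jordan domain about $p$ with closure in the
Fatou set, using $D_p$ if $p\in P_f^\infty$. Join its boundary to a vertex of
$G_0$ by an arc, a \emph{spoke}, in the face containing $p$. Each face now
determines a closed 2-cell in $M$ whose open cell misses $V$. The lifts of these
cells by $f^n$ cover $J$. For large $n$ they have diameter less than $\eta$, by
Lemma~\ref{lem:cells}.

If $s$ is a lifted cell, then $s\cap f^{-n}(G_0)$ is a lift of the boundary walk of
a face, so it is a connected subgraph. If two distinct lifted cells share a point
outside $f^{-n}(G_0)$, then they share a lifted spoke. So any two lifted cells
which meet also meet in $f^{-n}(G_0)$. Let $Y(X)$ be the union of the sets
$s\cap f^{-n}(G_0)$ over all lifted cells $s$ which meet $X$.
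\end{proof}

\begin{prop}\label{prop:iter}
For all large $n$ there is a graph $G\subseteq J$ with $f^n(G)\subseteq G$ which
contains $V\cap J$, has all its leaves in $V$, and separates every two points of
$V\setminus J$.
\end{prop}
\begin{proof}
Subdivide $G_0$ so that it has no loops. Make it a network by taking small closed
stars about the vertices as nodes. Choose open disks $O_X\supseteq X$ with
$O_X\cap V\subseteq X$ so that, for distinct pieces, $O_X\cap O_{X'}$ is connected
if $X$ and $X'$ are incident and is empty otherwise. Choose $\ep\le\delta_0$ so
that each $O_X$ contains the closed $\ep$-neighborhood of $X$.

We apply \S\ref{sec:net} to $f^n$. The graph $\Gamma_1$ is then $f^{-n}(G_0)$. By
Lemma~\ref{lem:approx}, for large $n$ all the pieces of level 1 belonging to $Y(X)$
lie within $\delta(\ep)/2$ of $X$. For a node $v$, let $v^+$ be a spanning tree of
$Y(v)$. For a link $e$ joining $v$ to $w$, let $e^+$ be a shortest edge path in
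$Y(e)$ from $Y(v)$ to $Y(w)$. Conditions (R1)--(R4) hold with $\delta=\delta(\ep)$.

Let $(X_j)$ be a thread converging to $z$. Lemma~\ref{lem:track} and the choice of
$\ep$ give $z\in O_{X_j}$. At level $j$ the disks of distinct nodes are disjoint,
and so are the disks of distinct links. Suppose that $O_v$ meets $O_e$ for a node
$v$ and a link $e$ of level $j$. The disk $O_e$ maps homeomorphically to level 0,
where the corresponding intersection is connected. It follows that $v$ contains an
endpoint of $e$. Thus (S) holds, and Proposition~\ref{prop:limit} applies.
\end{proof}

\section{From a union of arcs to a graph}\label{sec:root}

The next theorem is the main step. It assumes nothing about how the arcs of $K$
meet one another.

\begin{thm}\label{thm:root}
Let $K\subseteq J$ be a connected invariant set which contains $V\cap J$ and is a
finite union of arcs. Suppose that every point of $K\setminus V$ is an interior
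point of an arc in $K$. Then there is an invariant graph $G\subseteq J$ which
contains $V\cap J$, has all its leaves in $V$, and separates every two points of
$V\setminus J$ that $K$ separates.
\end{thm}
\begin{proof}
We construct a network containing $K$ and a replacement to which
Proposition~\ref{prop:limit} applies.

\emph{The singular set $Z$.} Let $Z$ be the union of $V\cap J$ and the set of
points near which $K$ is not an open arc. This set is compact. Suppose that
$x\in K$ and $f(x)\notin Z$. Then $x\notin V$ and $f$ is a local homeomorphism at
$x$, so $f^{-1}(K)$ is an open arc near $x$. It contains $K$, and $K$ contains an
arc through $x$. So $x\notin Z$. Thus $Z$ is invariant.

Write $K$ as a union of arcs $a_1,\dots,a_l$. Suppose that $x\in K$ is not an
endpoint of any $a_i$, and is not in the boundary of any $a_i\cap a_j$ relative to
$a_i$. Then all the arcs containing $x$ coincide near $x$. Each of these relative
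boundaries is a compact nowhere dense subset of an arc. So $Z$ lies in a finite
union of compact zero-dimensional sets, and it is totally disconnected.

\emph{The isolated set $\Lambda$.} Cover $Z$ by the interiors of finitely many
pairwise disjoint closed Jordan disks, each meeting $Z$, and let $U$ be their
union. We take the disks so small that they lie in $M$, miss $V\setminus J$,
contain at most one point of $V$ each, and have diameter less than both $\delta_0$
and $\delta(1)$. Their preimages under all iterates are then closed Jordan disks of
diameter less than 1.

Put $U_k=\bigcap_{i=0}^kf^{-i}(U)$, and let $Q$ be the union of the components of
$U_k$ which meet $Z$. There are finitely many of these, since
$Z\subseteq\interior U_k$, and their diameters are at most $\mu_k$. Fix $k$ so
large that $Q\subseteq\interior U$. Put
\[
W_m=\bigcap_{i=0}^m f^{-i}(Q),\qquad \Lambda=\bigcap_{m\ge0}W_m .
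\]
Then $\Lambda$ is compact and invariant, and $Z\subseteq\Lambda\subseteq J$. The
orbit of a point of $\Lambda$ stays in $\interior U$. So the point has a connected
neighborhood in $U_k$, and hence in $Q$. Thus $\Lambda\subseteq\interior Q$, and
$\Lambda\subseteq\interior W_m$ for every $m$.

\emph{Gaps and constants.} The components of $K\setminus\Lambda$ are open arcs,
which we call \emph{gaps}. If $O$ is an open set containing $\Lambda$, then
$K\setminus O$ meets finitely many gaps, each in a compact set. For each gap $g$
not contained in $\interior Q$, choose a closed Jordan disk $E_g$ such that
$E_g\cap K$ is an arc in $g$ and
$g\setminus\interior Q\subseteq\interior E_g$. We choose these disks disjoint from
one another and from $\Lambda\cup V$.

Choose $\ep\le\delta_0$ so small that
\begin{enumerate}
\item the distance from $\Lambda$ to $S^2\setminus Q$ exceeds $2\ep$;
\item every closed ball of radius $\ep$ which is centered outside $Q$ and meets $K$
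lies in some $E_g$.
\end{enumerate}
Put $\delta=\delta(\ep)$. Now choose $m$ so large that $\mu_m<\delta$ and that
$W=W_m$ lies within $\ep$ of $\Lambda$ and misses every $E_g$. We have
$f^{-1}(W)\cap Q=W_{m+1}\subseteq W\subseteq\interior Q$. Therefore
\begin{equation}\label{eq:dich}
\text{a connected subset of $f^{-1}(W)$ either lies in $W$ or misses $Q$.}
\end{equation}

\emph{The network $N$.} Let $K'$ be the set of points whose orbits stay in
$K\cup W$. It is compact and invariant, and $K\subseteq K'\subseteq J$. Let $N$ be
the component of $K'$ which contains $K$. Then $N$ is invariant and
$N\subseteq K\cup W$.

Every gap is open in $N$. Indeed, if $x\in K\setminus\Lambda$, then some point
$y=f^j(x)$ lies in $K\setminus Q$. Near $y$ the set $N$ equals $K$ and is an open
arc, and $f^j$ is a local homeomorphism at $x$. So near $x$ the set $N$ lies in an
open arc. It therefore coincides there with the gap.

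For each of the finitely many gaps $g$ not contained in $W$, let $e_g$ be the
smallest closed arc in $g$ which contains $g\setminus W$. These arcs are the links.
They miss $\Lambda$. The two components of $g$ minus the interior of $e_g$ are the
\emph{tails} of $e_g$. They lie in $W$, and their closures meet $\Lambda$.

Removing the interiors of the links from $N$ leaves a compact subset of $W$. Its
components are the nodes. Since $N$ is a continuum, every node contains an endpoint
of a link, and hence contains a tail. So there are finitely many nodes, and each
meets $\Lambda$. Their diameters are at most $\mu_m<\delta$. Thus $N$ is a network.
We note that
\begin{equation}\label{eq:innode}
\text{a connected subset of $N\cap W$ which meets $\Lambda$ lies in a node.}
\end{equation}
The reason is that an interior point of $e_g$ lies between two points of
$g\setminus W$, and these two points separate it from $\Lambda$ in $N$.

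\emph{Inner and outer nodes.} By \eqref{eq:dich}, a node $u$ of level 1 is either
\emph{inner}, meaning that it lies in $W$, or \emph{outer}, meaning that it misses
$Q$. In both cases $\diam u<\delta$.

If $u$ is inner, then $u\subseteq K'$. Also $u$ contains a point of
$Q\cap f^{-1}(\Lambda)=\Lambda$. So by \eqref{eq:innode}, an inner node which meets
$N$ lies in a node of level 0. An outer node which meets $N$ lies in some $E_g$, by
(2). The set $E_g\cap N$ is an arc in the interior of $e_g$. Finally, links of
level 1 miss $\Lambda$, because links of level 0 do.

\emph{The replacement of a node.} Let $v$ be a node of level 0. It is a continuum
in $f^{-1}(N)$. It meets some node of level 1, because it meets $\Lambda$, and it
contains every node of level 1 that it meets. A link of level 1 not contained in
$v$ has an interior point outside $v$. Hence the pieces of level 1 contained in $v$
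form a connected subgraph of $\Gamma_1$. Let $v^+$ be a spanning tree of this
subgraph. The node $v$ contains at most one point of $V$, and such a point lies in
a node of $v^+$.

To choose $O_v$, let $\hat v$ be the union of $v$ and those of its complementary
components which have diameter less than 1. For $i\le m+k$ the set $v$ lies in a
preimage under $f^i$ of a disk of $U$, and hence so does $\hat v$. So for $i\le m$
the connected set $f^i(\hat v)$ lies in $U_k$ and meets $Q$. Therefore
$\hat v\subseteq W$.

Suppose that $p\in V$ lies in a component $D$ of $\hat v\setminus v$. Then $p\in K$.
Since $K$ is a continuum not contained in $D$, it contains a continuum in
$\overline D\subseteq W$ which joins $p$ to $v$. By \eqref{eq:innode} we get
$p\in v$, a contradiction. So the nonseparating continuum $\hat v$ has an open disk
neighborhood $O_v$ with $O_v\cap V\subseteq v$.

\emph{The replacement of a link.} Let $e=e_g$ have its tails in the nodes $v$ and
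$w$. Suppose that a link $\ell$ of level 1 has an interior point in $g$. The set of
interior points of $\ell$ which lie in $K$ is relatively closed. It is also
relatively open, since near such a point $K$ is an open arc and $f^{-1}(N)$ equals
$\ell$. So $\ell\subseteq g$.

Let $\ell_1,\dots,\ell_r$ be the links of level 1 whose interiors meet the interior
of $e$, in order along $g$. Interior points of $e$ near its endpoints lie in $Q$,
so they lie in no node of level 1. Hence $r\ge1$, the link $\ell_1$ begins in one
tail, and $\ell_r$ ends in the other. These two ends lie in nodes of $v^+$ and
$w^+$. The subarc of $g$ between $\ell_i$ and $\ell_{i+1}$ lies in a node of level
1, which must be outer and contained in $E_g$. We thus have an edge path in
$\Gamma_1$. Erase its loops at outer nodes to obtain $e^+$, which still begins with
$\ell_1$ and ends with $\ell_r$.

The arc $\tilde e=e\cup\ell_1\cup\ell_r$, together with $E_g$ if that disk is
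defined, is a nonseparating continuum which misses $V$. Let $O_e$ be an open disk
neighborhood of it which misses $V$.

Members of $v^+$ lie in $v$. Links in $e^+$ lie in $g$ and meet the interior of $e$,
and nodes in $e^+$ lie in $E_g$. So the sets $X^+$ are disjoint, and (R1) holds. We
have arranged (R2). The paths required by (R3) run along the tails. A point of a
member of $e^+$ lies in $e$, or in the part of $\tilde e$ in a tail, or in an outer
node which meets $e$. This gives (R4) for links, and (R4) is trivial for nodes.

\emph{Condition {\rm(S)} for orbits which leave $Q$ infinitely often.} Let $(X_i)$
be a thread converging to $z$, and suppose that $f^j(z)\notin Q$. Let $C$ be as in
Lemma~\ref{lem:track}. The closed $\ep$-ball about $f^j(z)$ contains $f^j(C)$, so it
meets $N$. By (1) it misses $W$, so by (2) it lies in some $E_g$. Hence $X_j$ meets
the preimage of $E_g$ under $f^j$ which contains $z$. This preimage meets
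$f^{-j}(N)$ in a single arc, which is interior to one link of level $j$. So $X_j$ is
that link, and it is determined by $z$.

\emph{Condition {\rm(S)} for the remaining orbits.} Now suppose that
$f^j(z)\in\Lambda$ for all large $j$, and fix such a $j$. For a node $X$ put
$X^*=X$. For a link $X$ let $X^*$ be the union of $X$ and the nodes at its ends. We
claim that if $X$ has level $s$ and $Y\in X^+$, then
\begin{equation}\label{eq:star}
Y^*\cap f^{-s}(Q)\subseteq X^* .
\end{equation}
If $X$ is a node, then all members of $X^+$ lie in $X$. If $X$ is a link, then the
nodes in $X^+$ miss $f^{-s}(Q)$. The links in $X^+$ lie in the lift of an arc
$\tilde e$ through $X$, and this lift lies in $X^*$. The two end nodes of the path
$X^+$ also lie in $X^*$. This proves \eqref{eq:star}.

Let $(X_i)$ be a thread converging to $z$. For $i>j$, Lemma~\ref{lem:track} gives a
point $y_i\in X_i$ such that $f^s(y_i)$ is within $\ep$ of $f^s(z)$ for all
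$s\le i$. By (1), $f^s(y_i)\in Q$ for $j\le s\le i$. Applying \eqref{eq:star}
repeatedly gives $y_i\in X_j^*$. Since $y_i\to z$, we have $z\in X_j^*$. But $z$ lies
in no link of level $j$, because $f^j(z)\in\Lambda$. So $X_j$ is equal or incident to
the unique node of level $j$ which contains $z$.

Thus (S) holds. Since $K\subseteq N\subseteq J$, Proposition~\ref{prop:limit} gives the
required graph.

This proves Theorem~\ref{thm:root}.
\end{proof}

\section{The realization theorems}\label{sec:real}

\begin{thm}\label{thm:main}
Let $f$ be an expanding or B\"ottcher expanding Thurston map, and let $V$ be a finite
invariant set containing $P_f$. Then there is an invariant graph $H\supseteq V$, and
$f$ is the subdivision map of an fsr with 1-skeleton $H$. Moreover, $H\cap J$ is an
invariant graph which separates every two points of $V\setminus J$, and the rest of
$H$ consists of one ray from each point of $V\setminus J$.
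\end{thm}
\begin{proof}
For each $p\in V\setminus J$ choose a ray $R_p$ from $p$ so that $f(R_p)=R_{f(p)}$.
To do this, use the rays of angle 0 at the points of $P_f^\infty$ and lift. Add the
landing points of these rays to $V$, together with some of their preimages if
necessary, so that $V$ is a marked set.

Let $n$ and $G_1$ be an integer and a graph given by Proposition~\ref{prop:iter}. Put
\[
K=G_1\cup f(G_1)\cup\dots\cup f^{n-1}(G_1).
\]
This set is invariant. Each $f^j(G_1)$ is a subcontinuum of $f^{-(n-j)}(G_1)$, so it
is a graph. It meets $G_1$ in $V\cap J$, so $K$ is connected. If
$f^j(x)\notin V$ with $x\in G_1$, then $x$ is not a leaf and $f^j$ is locally
injective at $x$. So $K$ satisfies the hypotheses of Theorem~\ref{thm:root}. Let $G$
be the resulting graph, and let $H$ be the union of $G$ and the rays $R_p$.

Let $V'$ be the union of $V$ and the set of points of valence at least 3 in $H$. It is
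finite and invariant, and it contains the leaves of $H$. Take $H\cap f^{-m}(V')$ as
the vertex set of $H$. The boundary of every face contains an arc of $G$, and by
Lemma~\ref{lem:cells} the edges in $G$ are small if $m$ is large. So for large $m$
every face has at least three sides. The edges and vertices form invariant sets, and
every critical value is a vertex. Hence the inverse image of this CW structure is a
subdivision of it, and $f$ maps its open cells homeomorphically onto open cells.

This proves Theorem~\ref{thm:main}.
\end{proof}

In a \emph{cellular Markov partition} \cite[Chapter 5]{BM} the closed cells must in
addition be embedded, so the faces must be Jordan domains.

\begin{thm}\label{thm:markov}
Every expanding Thurston map $f$ has an invariant graph which contains $P_f$ and whose
faces are Jordan domains. Hence $f$ has a cellular Markov partition.
\end{thm}
\begin{proof}
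Let $H\supseteq P_f$ be an invariant graph, and put $H_m=f^{-m}(H)$. These invariant
graphs increase with $m$, and the diameters of their faces tend to 0.

We first remove the leaves in $P_f$. Suppose that $p\in P_f$ has period $q$ and is a
leaf of every $H_m$. Then the cycle of $p$ contains no critical point, and all its
points are leaves of every $H_m$. Let $t$ be the face of $H$ adjacent to $p$. The face
of $H_q$ adjacent to $p$ lies in $t$, and $f^q$ maps it homeomorphically onto $t$. Let
$\psi\colon t\to t$ be the inverse map. The sets $\psi^k(t)$ shrink to $p$, which is not
in $t$.

By Lemma~\ref{lem:approx}, for some $m$ there is an arc $\sigma\subseteq t\cap H_m$
which joins a point to its image under $\psi$. Consider the pairs of points of $\sigma$
of the form $(y,\psi^r(y))$ with $r\ge1$. They form a compact set which misses the
diagonal. Choose such a pair for which the subarc $\beta$ between its points is
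minimal. Then $\beta$ meets $\psi^s(\beta)$, for $s\ge1$, only when $s=r$, and then only
in an endpoint. So
\[
b=\{p\}\cup\bigcup_{k\ge0}\psi^k(\beta)
\]
is a union of $r$ arcs which meet only at $p$. Since $f^q(b)\subseteq b\cup H_m$, the
continuum $H_m\cup b\cup f(b)\cup\dots\cup f^{q-1}(b)$ is invariant. Away from the cycle
of $p$ it lies locally in some $H_l$. Near a point of the cycle it is a star with $r+1$
arms. So it is a graph, and we replace $H$ by it.

After finitely many such steps, no periodic point of $P_f$ is a leaf of every $H_m$. Then
for large $m$ no point of $P_f$ is a leaf of $H_m$. Choose disjoint arcs in $H_m$, one
through each point of $P_f$, with that point in its interior. Join them by further arcs to
form a Jordan curve. Applying Lemma~\ref{lem:approx} to the joining arcs, we obtain a
Jordan curve in some $H_l$ which contains $P_f$.

Let $B$ be the largest subgraph of $H_l$ which contains this curve and has no cut point.
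Its faces are Jordan domains, and each component of $H_l\setminus B$ is attached to $B$ at
one point. These faces contain no critical value, so their closures lift homeomorphically.
Hence each component of $f^{-1}(H_l)\setminus f^{-1}(B)$ is attached to $f^{-1}(B)$ at one
point. Now $B$ lies in $f^{-1}(H_l)$, has no cut point, and contains at least two points of
$f^{-1}(B)$, namely those of $P_f$. So $B\subseteq f^{-1}(B)$. Choosing vertices as in
Theorem~\ref{thm:main} gives a cellular Markov partition.

This proves Theorem~\ref{thm:markov}.
\end{proof}

\section{The contraction theorems}\label{sec:contr}

Now let $f$ be any Thurston map. Let $\phi_f$ be the virtual endomorphism of its orbifold
fundamental group, and let $\rho_f$ be the contraction ratio of $\phi_f$. Thus $\phi_f$ is
contracting exactly when $\rho_f<1$. These notions, and the notion of a contracting fsr,
are defined in \cite[\S\S4--5]{FPP1}. We use the following results.
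\begin{enumerate}
\item[(a)] \cite[Theorem 6.2]{FPP1} If $f$ is Thurston equivalent to a subdivision map,
then for some choice of $\phi_f$, some word length and some constants $a,b$,
\begin{equation}\label{eq:linear}
\|\phi_f^n(g)\|\le a\|g\|+bn\qquad\text{for all $n\ge0$ and $g\in\operatorname{dom}(\phi_f^n)$.}
\end{equation}
\item[(b)] \cite[Theorem 6.5]{FPP1} If $f$ is Thurston equivalent to the subdivision map of
$\cR$, then $\phi_f$ is contracting if and only if $\cR$ is.
\item[(c)] \cite[Theorem 9.1]{FPP1} If $f$ has a Levy cycle, then $\phi_f$ is not
contracting.
\item[(d)] \cite[Theorem A]{BD} If $f$ has no Levy cycle and its orbifold is not
$(2,2,2,2)$, then $f$ is Thurston equivalent to a B\"ottcher expanding map.
\end{enumerate}

If the orbifold is $(2,2,2,2)$, then $f$ is equivalent to the map induced by an integral
affine map $x\mapsto Ax+c$ on the quotient of $\mathbb R^2$ by the group
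$\{x\mapsto\pm x+2\lambda:\lambda\in\mathbb Z^2\}$. This map is B\"ottcher expanding if both
eigenvalues of $A$ have modulus greater than 1; see \cite[\S2]{FPP2}. On the translation
subgroup, which has index 2, the virtual endomorphism acts as $\pm A^{-1}$. So $\rho_f$ is the
spectral radius of $A^{-1}$.

\begin{thm}\label{thm:contr}
Let $f$ be a Thurston map. Then $\phi_f$ is contracting if and only if $f$ is Thurston
equivalent to the subdivision map of a contracting fsr.
\end{thm}
\begin{proof}
One direction is part of (b). Conversely, suppose that $\phi_f$ is contracting. By (c), (d)
and the preceding paragraph, $f$ is equivalent to a B\"ottcher expanding map. That map is the
subdivision map of an fsr by Theorem~\ref{thm:main}, and the rule is contracting by (b).
\end{proof}

\begin{thm}\label{thm:conv}
Let $f$ be a Thurston map which has no Levy cycle or whose orbifold is $(2,2,2,2)$. The
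following are equivalent.
\begin{enumerate}
\item $f$ is Thurston equivalent to a subdivision map.
\item Some iterate of $f$ is Thurston equivalent to a subdivision map.
\item A bound \eqref{eq:linear} holds.
\item $\rho_f\le1$.
\end{enumerate}
They fail exactly when the orbifold is $(2,2,2,2)$ and $A$ has an eigenvalue of modulus less
than 1.
\end{thm}
\begin{proof}
Statement (1) implies (2), and it implies (3) by (a). Statement (3) implies (4). If $A$ has an
eigenvalue of modulus less than 1, then so do its powers. So (4) fails for every iterate of
$f$, and all four statements fail.

It remains to prove (1) in the other cases. By Theorem~\ref{thm:main}, we need only consider a
matrix $A$ with an eigenvalue of modulus 1. Since $\det A=\deg f\ge2$, the eigenvalues are then
$\pm1$ and $\pm\deg f$. Both eigenlines have rational slope. The lines parallel to them through
the points of $\mathbb Z^2$ form a locally finite grid of parallelograms. The group preserves
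this grid, and the affine map takes it into itself. Its image in the sphere is the 1-skeleton of
the required fsr.
\end{proof}

For iterates, the case of orbifold $(2,2,2,2)$ was settled in \cite{FPP2}. We also note that
\cite[Theorem 8.2]{FPP1} now applies to every postcritically finite rational map: its Julia set
is the Gromov boundary of the fat path subdivision graph of an fsr for the map itself.

\section{Levy obstructions}\label{sec:levy}

Theorem~\ref{thm:conv} leaves out the maps which have a Levy cycle and whose orbifold is not
$(2,2,2,2)$, and we do not classify these. Some of them are subdivision maps \cite{FPP1}, while
others have no iterate equivalent to one \cite{FPP2}. Our construction needs the shrinking
property \eqref{eq:shrink}, which fails along a Levy cycle. It also gives no useful bound on the
number of tiles. We end with three questions.
\begin{enumerate}
\item If $f$ has a Levy cycle and some iterate of $f$ is Thurston equivalent to a subdivision
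map, is the same true of $f$?
\item Is there a sharper form of \eqref{eq:linear} which characterizes subdivision maps among all
Thurston maps?
\item How many tiles are needed for a rational map of given degree with a given number of
postcritical points?
\end{enumerate}

\end{document}
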